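\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bd}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{On minimal energy levels in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A smoothly embedded five-sphere in $\R^6$ is constructed on which every characteristic is dense. By a theorem of Fish and Hofer there is no such hypersurface in $\R^4$, while the construction also works in all higher dimensions. This gives the complete answer to a question of Herman. As a consequence we determine the dimensions in which a closed coisotropic submanifold of $\R^{2n}$ must contain a non-trivial closed invariant subset.
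\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a closed connected coisotropic submanifold of the standard symplectic space $(\R^{2n},\Omega)$. The kernel of $\Omega|_N$ is tangent to a foliation, whose leaves are the \emph{characteristics} of $N$. When $N$ is a hypersurface, they are the orbits of any Hamiltonian having $N$ as a regular level. We call $N$ \emph{minimal} if every characteristic is dense in $N$. The following question was asked in \cite{Her98}.

\begin{question}[Herman]
For $n\ge2$, does $\R^{2n}$ contain a minimal closed $C^\infty$ hypersurface?
\end{question}

Fish and Hofer \cite{FH23} proved that the answer is negative for $n=2$, and Prasad \cite{Pra24} found infinitely many closed invariant sets on every closed hypersurface in $\R^4$. In any dimension $2n\ge4$, a minimal hypersurface cannot have contact type \cite{Vit87}, and its flow cannot be uniquely ergodic \cite{GN15}. Hypersurfaces without closed characteristics were constructed for $n\ge3$ in \cite{Gin95,Gin97,Her99,Ker02}, but each of them has a small closed invariant set, the core of a plug.

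Our main result is that the theorem of Fish and Hofer already fails in the next dimension.

\begin{theorem}\label{thm:main}
There is a $C^\infty$ embedding $S^5\to\R^6$ with minimal image. More generally, for every $n\ge3$ the inclusion of the round sphere in $\R^{2n}$ is a $C^0$ limit of $C^\infty$ embeddings with minimal image.
\end{theorem}

Thus Herman's question has a positive answer if and only if $n\ge3$. By Darboux's theorem, every symplectic manifold of dimension at least six contains a minimal hypersurface. The proof occupies \S\ref{sec:proofs} and is outlined in \S\ref{sec:outline}. It is designed for the borderline case $n=3$; for larger $n$ the additional variables play no role.

\subsection{Coisotropic submanifolds without invariant subsets}

Cant and Zhang \cite[\S1.5.1]{CZ24} ask whether a closed coisotropic submanifold of dimension $d>n$ must contain a closed union of characteristics other than $\emptyset$ and itself. In $\R^{2n}$ this is true in exactly one case.

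\begin{theorem}\label{thm:coiso}
Let $n<d<2n$. Then $\R^{2n}$ contains a minimal closed coisotropic submanifold of dimension $d$ if and only if $(n,d)\ne(2,3)$.
\end{theorem}

\begin{proof}
The pair $(2,3)$ is excluded by \cite[Theorem 1]{FH23}. Taking the product with a circle in $\R^2$ preserves minimality and raises both $n$ and $d$ by one. Hence Theorem \ref{thm:main} covers all $d\ge n+2$, and it remains to treat $(n,d)=(3,4)$. For this we use the horocycle flow, as in \cite{Gin97}.

Let $Y$ be the quotient of $\mathrm{PSL}(2,\R)$ by the $(2,3,7)$ triangle group. It is a Brieskorn homology sphere \cite{Mil75}, so it embeds in $\R^5$ with trivial normal bundle. The horocycle flow on $Y$ preserves a volume form and all its orbits are dense \cite{Hed36}. Contracting the volume form with the flow gives an exact two-form, which extends to an exact symplectic form on $V=Y\times(-\epsilon,\epsilon)$.

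By Gromov's theorem on open symplectic manifolds \cite[Theorem 12.1.1]{EM02}, a neighbourhood of $Y$ in $V$ embeds symplectically in $\R^6$, provided the differential of some embedding $V\to\R^6$ is homotopic through injective bundle maps to a symplectic one. Since $H^2(V;\Z)=0$, the symplectic bundle $TV$ is trivial, and a normally framed embedding gives a map $V\to\mathrm{GL}^+(6,\R)$. This map deforms into $\mathrm U(3)$, because $\mathrm{SO}(6)/\mathrm U(3)=\mathbb{CP}^3$. So the theorem applies. The symplectic normal bundle is also trivial, and therefore $\R^6$ contains a copy of $Y\times S^1\subset V\times\R^2$, where $S^1$ is a small circle. This submanifold is coisotropic and minimal.
\end{proof}

\subsection{The spectral capacity of a minimal hypersurface}

Let $c$ be the spectral capacity, extended to compact sets by outer regularity as in \cite{CZ24}. The capacity of our hypersurfaces is not carried by any smaller set.

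\begin{proposition}
The hypersurfaces $\Sigma$ constructed below satisfy $c(\Sigma)>0$, while $c(B)=0$ for every closed subset $B\subsetneq\Sigma$.
\end{proposition}

\begin{proof}
By the remark at the end of \S\ref{sec:proof-main}, $\Sigma$ is a limit of spheres on which $\Omega$ is isomorphic to its restriction to an ellipsoid, of size bounded from below. These spheres have restricted contact type, so their capacities are bounded below by their least Reeb periods \cite[\S1.4]{CZ24}. Outer regularity gives $c(\Sigma)>0$.

Each point of $B$ lies in a flow box with both ends outside $B$. Adding finitely many functions supported in such boxes, we get a function which increases strictly along the flow at all points of $B$. The Hamiltonian vector field of an extension is transverse to $\Sigma$ along $B$. So $B$ has zero displacement energy, and $c(B)=0$ by the energy-capacity inequality.
\end{proof}

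\subsection{Plugs and conjugations}\label{sec:outline}

The proof builds on two known methods. The first is the plug of Wilson \cite{Wil66}, made symplectic by Ginzburg and Herman. Ours has a torus symmetry and is closest to that of Kerman \cite{Ker02}; see also \cite{Cie97} for the relation between plugged hypersurfaces and the original ones. The second is approximation by conjugation \cite{AK70}, used for Hamiltonian flows in \cite{Kat73}, in the Baire category form of \cite{FH77}.

We insert a plug in an ellipsoid, called the \emph{host}, so as to trap its $n$ exceptional orbits. The plug contains an open set filled with closed characteristics, the \emph{slow region}. Given an open set $U$, we must make every characteristic meet $U$ by a small perturbation, without leaving this class of examples. Conjugation applies separately to the host and to the slow region, and it succeeds when $U$ meets each component of the slow region.

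The new step is to make the slow region pass through $U$. After a perturbation of size $\delta$, most orbits cross the old slow region in time of order $1/\delta$. A second perturbation, of nearly the same size, can then steer them by a definite amount. Our slow region winds around the orbits of the host. So an orbit can leave it, follow the host for many turns, visit $U$, and be steered back to its starting point, undoing those turns. We show that the result is again a plugged ellipsoid, in other coordinates.

In dimension six the trapped orbits form a hypersurface, and the excursion to $U$ cannot avoid it by general position. We deal with this by tilting the trapped set and sliding the exceptional orbits along it. Moreover, a component of the slow region which winds separates the others, and these have to be reached in a second stage.

The method depends on the symmetry of the host, and leaves open the following.

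\begin{question}
Is every closed connected hypersurface in a symplectic manifold of dimension at least six a $C^0$ limit of minimal ones?
\end{question}

\section{Proofs}\label{sec:proofs}

Fix $n\ge3$, and put $m=n-1$ and $\T=\R/\Z$. A \emph{Hamiltonian structure} is a closed two-form with one-dimensional kernel. Convergence is in the $C^\infty$ topology unless stated otherwise, and $\iota_{X_H}\omega=-dH$. We use three elementary facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Compactly supported Hamiltonian isotopies of a connected symplectic manifold act transitively on tuples of distinct points.
\item\label{F2} A compactly supported vector field tangent to an isotropic submanifold $L$ is the restriction of some $X_H$ with $H|_L=0$. By cutting off, $H$ can be made $C^0$ small and supported near the support of the vector field.
\item\label{F3} If the characteristics of a Hamiltonian structure are the orbits of a free circle action, then the quotient is symplectic. Its Hamiltonian isotopies lift horizontally to isotopies preserving the structure.
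\end{enumerate}

\subsection{The models}

\subsubsection{A function on the cylinder}

The shape of the plug is governed by a function $b(z,s)$ on $\T\times\R$. Fix the base points
\[
(z_1,s_1)=(0,-3),\qquad (z_2,s_2)=(\tfrac12,-3),\qquad (z_3,s_3)=(0,3).
\]
Let $Y_j$ be a subset of the cylinder containing $(z_j,s_j)$. A \emph{chord path} in $Y_j$ is a continuous path $\xi\mapsto(s,z_-,z_+)\in\R^3$, defined on $[-1,1]$, with $z_-\le z_+$ and $(z_\pm,s)\in Y_j$. We require $z_\pm=z_j$ and $s=(1-\xi/6)s_j$ for $\xi\le0$, and $s/s_j\le1$ for $\xi\ge0$.

\begin{lemma}\label{lem:b}
There are a smooth function $b:\T\times\R\to[-2,2]$ and an open set $\cN\subset\{b=0\}$, both independent of $s$ on each of the two ends $|s|\ge2$, with the following properties.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} Each circle $\T\times\{s\}$ meets $\cN$, $\{b\ge1\}$ and $\{b\le-1\}$. If $z',z''\in\R$ and $(z',s),(z'',s)\in\cN$, then $\int_{z'}^{z''}u(b(z,s))\,dz=0$ for every odd continuous function $u$.
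\item\label{B2} For $0<r<1$, the set $\{|b|=r\}$ meets each circle in a null set.
\item\label{B3} The set $\{|b|\ge1\}$ has three components $Y_j\ni(z_j,s_j)$, and $Y_1=\{b\ge1\}$.
\item\label{B4} For each integer $N\ge0$ there is a chord path in $Y_1$, with $|s|<4$ and $|z_\pm|\le N+3$, which ends at $(3,-N-\frac12,N+\frac12)$.
\item\label{B5} For $j=2,3$ there is a chord path in $Y_j$, with $|s|<4$ and $z_+-z_-<1$, whose last interval $(z_-,z_+)\times\{s\}$ meets $Y_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\ell>0$ and an even smooth function $\beta$ supported in $[-\ell,\ell]$. We require that $\beta$ is analytic with $\beta'<0$ on $(0,\ell)$, and that $\beta(z)+\beta(\ell-z)=1$ on $[0,\ell]$. A word in the letters $\pm$ stands for a sum of translates of $\pm\beta$ with disjoint supports, placed in that order in $(-\frac38,\frac58)$. We deform such sums by moving the letters, and by the following moves and their inverses.

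\emph{Birth.} A new $+$ and a new $-$ appear, with a common coefficient growing from $0$ to $1$.

\emph{Split.} The coefficients of one $+$ and one $-$ grow together from $1$ to $2$. Each is then regarded as a sum of two letters, and the two pairs are pulled apart at the same speed.

As $s$ runs through $[-2,0]$, let $b(\cdot,s)$ pass through the words
\begin{gather*}
{+_1}{-_1},\qquad {+_1}{+_2}{-_1}{-_2},\qquad {+_1}{-_3}{+_2}{-_1}{+_3}{-_2},\\
{+_1}{-_3}{-_4}{+_2}{+_4}{-_1}{+_3}{-_2},\qquad {+_1}{-_3}{-_4}{+_2}{+_3}{-_2},\qquad {+_1}{-_3}{+_2}{-_2}.
\end{gather*}
The moves are a split, the birth of $+_3$ and $-_3$, a split of $+_2$ and $-_3$, the death of $+_4$ and $-_1$, and an inverse split. The first word has centres $0,\frac12$ and the last has centres $-\frac14,0,\frac14,\frac12$. Keep $b$ independent of $s$ for $s\le-2$ and near $s=0$. Extend it by $b(z,s)=b(z+\frac12,-s)$. Let $\cN$ be a thin neighbourhood of the two rays $\{z=-\frac38,\ s\le0\}$ and $\{z=\frac18,\ s\ge0\}$.

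On each circle the positive and negative parts of $b$ are equidistributed. Near $s=0$ this also holds on each arc between the rays. This proves \ref{B1}. On each circle $b$ is piecewise analytic, and it is not constant on any interval where $0<|b|<1$. (On the overlap of two letters, look at an endpoint, where one of them is flat.) This proves \ref{B2}.

Between the centres of two letters of the same sign, $|b|\ge1$ if their distance is at most $\ell$, and $|b|<1$ otherwise. So each point of $\{|b|\ge1\}$ is joined within this set to the centre of a letter. Over $s\le0$ the positive letters form one connected track, and the negative letters form the two tracks $\{1,2\}$ and $\{3,4\}$. At $s=0$ each negative track is joined to the symmetric copy of the other. This proves \ref{B3}.

Following $+_1$, $+_2$ and their symmetric copies gives functions $z_\pm(s)$ on $[-3,3]$ with $0\le z_+-z_-\le1$, $z_\pm(-3)=0$ and $z_\pm(3)=\pm\frac12$. Return to $s=-3$ along $(z_+-1,z_-+1)$, go out again along $(z_--1,z_++1)$, and repeat. This proves \ref{B4}. For \ref{B5}, follow $-_1$ and $-_2$ up to the third word, or follow their symmetric copies.
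\end{proof}

\subsubsection{Hosts}

Let $(\mathsf a_i,\varphi_i)$, $0\le i\le m$, be the action-angle coordinates of $\R^{2n}$, with $\varphi_i\in\T$. Fix a large number $\mathsf a$, and put
\[
z=\varphi_m,\qquad \zeta=\textstyle\sum\mathsf a_i-n\mathsf a,\qquad \theta_i=\varphi_i-\varphi_m,\qquad I_i=\mathsf a_i-\mathsf a\qquad(0\le i<m).
\]
Then $\Omega=d\zeta\wedge dz+dI\wedge d\theta$. Write $I=(I_0,y)$ and $y=(s,y')\in\R\times\R^{n-3}$. When $n=3$ there is no $y'$.

For $\alpha\in\R^m$ with $|\alpha|<\frac12$, let $E_\alpha$ be the ellipsoid $\{\zeta=\ip{\alpha,I}\}$. Call $\alpha$ \emph{admissible} if its frequencies $1-\alpha_0,\dots,1-\alpha_{m-1},1$ are proportional to pairwise coprime integers. Such $\alpha$ are dense, as one sees by using primes. For admissible $\alpha$ the characteristics are the orbits of a circle action, which is free outside the $n$ coordinate circles $C_i$.

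Let $S=E_0$ be the round sphere. We use $(z,\theta,I)$ as coordinates on it, so that $\sigma_0:=\Omega|_S=dI\wedge d\theta$ has kernel $\bd_z$. The plug will be supported in the compact set
\[
K=\{|I_0|\le3,\ |y|\le7,\ (z,s)\notin\cN\}\subset S,
\]
which contains no entire characteristic of $\sigma_0$. For a function $A(z,I)$, let $\phi_{\alpha,A}$ be the map into $E_\alpha$ which keeps $z$ and $I$ and replaces $\theta$ by $\theta+\nabla_IA$. Then
\begin{equation}\label{eq:gauge}
\phi_{\alpha,A}^*(\zeta\,dz+I\,d\theta)=I\,d\theta+(\ip{\alpha,I}+\bd_zA)\,dz+d(\ip{I,\nabla_IA}-A).
\end{equation}

The position of the plug is given by a number $s_*\in(-5,-4)$ and an affine function $W(y)=w_0+\ip{w,y}$, with $w$ rational and $|W|<1$ on $\{|y|\le7\}$. Put $x=I_0-W(y)$, let $\Gamma=[s_*,4]\times\{0\}$ and $\Gamma_0=[-4,4]\times\{0\}$, and define
\begin{gather*}
\Lambda=\{x=0,\ y\in\Gamma_0\},\qquad K_\Gamma=K\cap\{x=0,\ y\in\Gamma\},\\
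Z_j=K_\Gamma\cap\{(z,s)\in Y_j\}.
\end{gather*}
We call $Z=Z_1\cup Z_2\cup Z_3$ the \emph{core}. A \emph{host} is a diffeomorphism $\phi:S\to E_\alpha$, with $\alpha$ admissible, such that:
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} the form $\sigma=\phi^*\Omega$ equals $\sigma_0$ near $K$;
\item\label{H2} $\phi=\phi_{\alpha,A}$ near $\Lambda$, for some $A$;
\item\label{H3} each circle $\phi^{-1}(C_i)$ meets the torus $\{z=0,\ x=0,\ y=(s_*,0)\}\subset Z$.
\end{enumerate}

Let $X$ be the symplectic manifold of characteristics of $\sigma$ other than the $\phi^{-1}(C_i)$. The complement of the image of $\Lambda$ in $X$ is connected. Indeed, $\phi(\Lambda)$ is the preimage of a segment in the interior of the moment simplex, and this simplex has dimension $m\ge2$.

For the same reason $S\setminus\Lambda$ is connected. Applying \ref{F1} and \ref{F3} to the Hopf fibration on it, we obtain a host with $\alpha=0$ and $\sigma=\sigma_0$.

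\subsubsection{Plugs}

A \emph{profile} is a smooth function $f(x,r,y)$ on $\R\times[0,2]\times\R^{m-1}$ such that:
\begin{enumerate}[label=(P\arabic*)]
\item $f=x$ outside a compact subset of $\{|x|<1,\ r>\frac12,\ |y|<6\}$;
\item $\bd_xf\ge0$, and $f=0$ wherever $\bd_xf=0$;
\item\label{P3} for some $\rho\in(0,1)$, the function $f$ is independent of $y$ on the $\rho$-neighbourhood of $\Gamma$, and equals $v(r)x$ there when $|x|<\rho$. For some \emph{threshold} $r_0<1$ we have $v=0$ on $[r_0,2]$ and $v>0$ on $[0,r_0)$, and $v$ is a multiple of $\exp(-1/(r_0-r))$ just below $r_0$.
\end{enumerate}

Fix an odd smooth function $\varsigma$ equal to $1$ on $[\frac12,2]$. Fix a smooth function $g(x,y)$ with compact support in $\{|x|<2,\ |y|<7\}$, equal to $x$ on $\{|x|\le1,\ |y|\le6\}$. We regard
\[
f=f(x,|b|,y),\qquad \zeta=\varsigma(b)g(x,y),\qquad J=(f+W(y),y)
\]
as functions near $K$. A \emph{model} consists of $W$, $s_*$, a host and a profile. We denote it by the associated two-form
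\[
\omega=\sigma+d\bigl((f-x)\,d\theta_0+\zeta\,dz\bigr).
\]
It equals $\sigma$ outside $K$, and $dJ\wedge d\theta+d\zeta\wedge dz$ near $K$. It is a Hamiltonian structure: near the support of $f-x$ we have $\zeta=\pm x$, so the slices $\{\theta_0=\mathrm{const}\}$ are symplectic, and elsewhere in $K$ the slices $\{z=\mathrm{const}\}$ are symplectic.

Put $\theta'=(\theta_1,\dots,\theta_{m-1})+\theta_0w$. These are linear coordinates on $\T^m/\Sc$, where $\Sc$ is the circle subgroup on which $d\theta'=0$. Let $P=\R^{m-1}\times\T^m/\Sc$, with points $p=(y,\theta')$ and symplectic form $\omega_P=dy\wedge d\theta'$. Near $K$ we have
\begin{equation}\label{eq:model}
\sigma=dx\wedge d\theta_0+\omega_P,\qquad \omega=df\wedge d\theta_0+\omega_P+d\zeta\wedge dz.
\end{equation}
Vector fields on quotients by $\Sc$ are lifted to the kernel of $d\theta_0$, unless stated otherwise.

Let $D\subset K$ be the compact set where $\bd_xf=0$. It contains $Z$, and $J(D)$ lies in the hyperplane $\{I_0=W(y)\}$.

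\begin{lemma}\label{lem:plug}
\textup{(a)} For $J\notin J(D)$, regard $\zeta$ as a function of $(z,J)$, and let $\Pi(z,J)$ be its primitive in $z$ which vanishes for $(z,s)\in\cN$. Put $\Theta=(z,\theta+\nabla_J\Pi,J)$ on $K$, and $\Theta=\mathrm{id}$ elsewhere. Then $\Theta$ is a diffeomorphism from the complement of $K\cap\{J\in J(D)\}$ onto the complement of $K\cap\{I\in J(D)\}$, and $\Theta^*\sigma=\omega$.

\textup{(b)} A characteristic of $\omega$ whose closure misses $D$ agrees, outside $K$, with a characteristic of $\sigma$ which misses $Z$.
\end{lemma}

\begin{proof}
For $J\notin J(D)$, the equation $f+W=J_0$ determines $x$ as a smooth function of $(|b|,J)$. So $\zeta$ is an odd function of $b$ for fixed $J$. By \ref{B1}, $\Pi$ is well defined and vanishes outside $K$. Finally $dJ\wedge d\nabla_J\Pi=d\zeta\wedge dz$. This proves (a).

Near $K$ and off $D$, the functions $(z,\theta,J)$ are local coordinates, and $\ker\omega$ is spanned by $\bd_z-\nabla_J\zeta\cdot\bd_\theta$. So a characteristic as in (b) which enters $K$ keeps its value of $J$, and leaves $K$ when $(z,s)$ next reaches $\cN$. In between, $\theta$ changes by $-\nabla_J\int\zeta\,dz$. The integral is smooth near this value of $J$ and vanishes off $J(D)$, so the change is zero. Thus the passage has the same ends as the corresponding characteristic segment of $\sigma_0$.

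If that segment met $Z$, the passage would contain a point with $f=0$, $|b|\ge1$ and $y\in\Gamma$. The function $f(\cdot,|b|,y)$ is then monotone and vanishes near $0$, so all its zeros are critical. The point would lie in $D$, a contradiction.
\end{proof}

\subsubsection{Operations on models}\label{sec:operations}

We use five operations.

\emph{Shrinking.} There are profiles $f_1$ with $f_1-x$ supported in any given neighbourhood of $\{0\}\times[1,2]\times\Gamma$. One can take
\[
f_1=x-x\,u_1(x)u_2(y)(1-v_1(r)),
\]
where $0\le v_1\le1$, and $u_1,u_2$ are cut-off functions with $xu_1'\le0$. Suppose the threshold of $f_1$ exceeds that of $f$. Then $(1-\delta)f+\delta f_1$ is a profile for $0<\delta<1$, and its set $D$ lies in that of $f_1$. So an arbitrarily small change of $\omega$ puts $D$ in any given neighbourhood of $Z$.

\emph{Tilting.} A small change of $W$, keeping $w$ rational, preserves every condition except \ref{H3}. The circles $\phi^{-1}(C_i)$ now cross $\{z=0\}$ at points which are only close to the required torus. Move these points onto the torus by a small Hamiltonian isotopy in the variables $(\theta,I)$. Apply it on all slices $\{z=\mathrm{const}\}$ near $K$, cut it off in $z$, and compose $\phi$ with the inverse map. This restores \ref{H3} and keeps \ref{H1} and \ref{H2}. The correction tends to the identity with the error. It is supported in any prescribed neighbourhood of $K_\Gamma\cap\{s=s_*\}$. We call it \emph{recentring}, and perform it whenever $W$ is changed.

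\emph{Symmetries.} The \emph{slow region} is
\[
M=\{|x|<\rho,\ \mathrm{dist}(y,\Gamma)<\rho,\ |b|>r_0\}.
\]
Let $M_j$ be its component containing $Z_j$. These are distinct, because $Y_1$ contains a loop around the cylinder, which separates $Y_2$ from $Y_3$. On $M$ we have $\omega=\omega_P\pm dx\wedge dz$, and the characteristics are the orbits of $\Sc$. By \ref{F3}, compactly supported Hamiltonian isotopies of $M/\Sc$ give diffeomorphisms of $S$ preserving $\omega$.

\emph{Sliding.} Choose one point as in \ref{H3} on each circle $\phi^{-1}(C_i)$, and let $(s_*,0,\theta'_i)$ be their images in $P$. Put
\[
K_*=K\cap\bigl\{x=0,\ p\in[s_*,-4]\times\{0\}\times\{\theta_i'\}\text{ for some }i\bigr\}.
\]
Let $s_*<s_*'<-4$. We claim that $\omega$ is carried to a model with $s_*'$ in place of $s_*$, and with the same $W$ and $f$, by a diffeomorphism supported in any given neighbourhood of $K_*\cap\{s\le s_*'\}$. The host changes only by a diffeomorphism supported in that neighbourhood.

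To see this, use \ref{F2} to find $H_0$ on $P$ whose time-one map moves the points $(s_*,0,\theta_i')$ along the segments to $(s_*',0,\theta_i')$. Let $\chi$ be a cut-off function with small support, equal to $1$ near $0$. In the coordinates $(z,x,p,\theta_0)$ consider
\[
\chi(t)X_{H_0}+\chi'(t)H_0\,\bd_{\theta_0},
\]
multiplied by a cut-off function of $z$ equal to $1$ near $K$. Let $k$ be its time-one map for $t=x$, and $\hat k$ its time-one map for $t=f$. On the supports, $f$, $\zeta$ and $\cN$ are independent of $p$. By \eqref{eq:model}, near $K$ the map $k$ preserves $\sigma$ and the map $\hat k$ preserves $\omega$. Both preserve $K$, and they agree outside it. Hence $\hat k_*\omega$ is the model with host $\phi\circ k^{-1}$, as claimed.

\emph{Changing the host.} The last operation is the following lemma. It is a Moser argument, given in \S\ref{sec:proof-host}.

\begin{lemma}\label{lem:host}
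Let $\phi$ be a host which equals $\phi_{\alpha,A}$ on an open set $\cV=\{I\in V\}$. Let $F$ be a compact union of characteristics of $\sigma$ with $\Lambda\subset F\subset\cV$. Let $\kappa$ be a diffeomorphism preserving $\sigma$, equal to the identity near $F$ and near the circles $\phi^{-1}(C_i)$.

Then, as admissible $\alpha'$ tend to $\alpha$, there are hosts $\phi':S\to E_{\alpha'}$ tending to $\phi\circ\kappa$, and functions $A'\to A$ on $\cV$, such that $\phi'=\phi_{\alpha',A'}$ on a fixed neighbourhood of $F$. In particular, the models with hosts $\phi'$ tend to the model with host $\phi$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

Let $\mathcal C$ be the set of pullbacks of models by diffeomorphisms of $S$. For an open set $U\subset S$, let $\mathcal G(U)$ be the set of Hamiltonian structures all of whose characteristics meet $U$. It is open, since $S$ is compact. Call $(\omega,U)$ \emph{good} if $\omega$ lies in the closure of $\mathcal C\cap\mathcal G(U)$.

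\begin{proposition}\label{prop:good}
The pair $(\omega,U)$ is good for every model $\omega$ and every non-empty open set $U$.
\end{proposition}

Assume this for now. The closure $\overline{\mathcal C}$ in the space of Hamiltonian structures is a Baire space. Since $\mathcal C$ is invariant under diffeomorphisms, each $\mathcal G(U)\cap\overline{\mathcal C}$ is open and dense in it. Let $U$ run through a countable basis. It follows that every model is a limit of Hamiltonian structures with all characteristics dense.

Take a model $\omega$ with $\sigma=\sigma_0$. Define $\iota:S\to\R^{2n}$ to be the inclusion outside $K$, and $(z,\theta,I)\mapsto(z,\theta,\zeta,J)$ on $K$. For fixed $(z,y)$ the curve $x\mapsto(f,\zeta)$ is embedded, because $f$ is monotone and $\zeta=\pm x$ near its critical points. So $\iota$ is an embedding, and $\iota^*\Omega=\omega$. After rescaling $S$ to unit size, $\iota$ tends uniformly to the inclusion as $\mathsf a\to\infty$.

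A closed form close to $\omega$ can be written as $\iota^*(\Omega+d\lambda)$, where $\lambda$ is small and supported in a fixed compact set. By Moser's argument, $\Omega+d\lambda$ is the pullback of $\Omega$ by a diffeomorphism close to the identity. So every such form is induced by an embedding close to $\iota$. This proves the theorem.\hfill$\square$

\emph{Remark.} Replacing $f$ by $(1-\delta)f+\delta x$ makes $D$ empty, so that $\Theta$ is a diffeomorphism of $S$. Thus every element of $\overline{\mathcal C}$ is a limit of structures isomorphic to those of the ellipsoids $E_\alpha$.

\subsection{Open sets which meet the core}

Two rules follow directly from the definition of a good pair.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $\psi_i^*\omega_i\to\omega$ for diffeomorphisms $\psi_i$, and each $(\omega_i,\psi_i(U))$ is good, then $(\omega,U)$ is good.
\item\label{R2} If $(\omega,U')$ is good, and each characteristic of $\omega$ through $\overline{U'}$ meets $U$, then $(\omega,U)$ is good.
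\end{enumerate}
By \ref{R1} we are free to apply the operations of \S\ref{sec:operations}.

\begin{lemma}\label{lem:core}
If $U$ meets $Z_1$, $Z_2$ and $Z_3$, then $(\omega,U)$ is good.
\end{lemma}

\begin{proof}
\emph{The core.} Consider small Lagrangian discs $\{x=0,\ \theta'=\mathrm{const}\}$ in $M/\Sc$. Finitely many of them meet all the $\T^m$-orbits in $Z$, and they are disjoint if the constants are distinct. By \ref{F1} we can move their centres into the image of $U$, and by \ref{F2} we can then contract the discs into it. So, after applying a symmetry, $U$ meets every $\T^m$-orbit in $Z$.

By compactness, $U$ contains a ball of fixed radius centred on each of these orbits. Tilt $W$ slightly, so that the new circle $\Sc$ is sufficiently dense in $\T^m$. Now every characteristic in $Z$ meets $U$, and so does every characteristic passing near $Z$. By \ref{R2} we may assume $U\supset Z$. By shrinking we may assume $U\supset D$.

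\emph{The host.} By \ref{H2} and \ref{H3}, each characteristic of $\sigma$ in the compact set $\Lambda\cup\bigcup\phi^{-1}(C_i)$ meets $Z$. By Lemma \ref{lem:plug}(b), its points outside $K$ lie on characteristics of $\omega$ which meet $U$. Hence there is an open set $B$ meeting all these characteristics of $\sigma$, such that $\overline B\cap K=\emptyset$ and every characteristic of $\omega$ through $\overline B$ meets $U$. The last property persists under small changes of the host.

By Lemma \ref{lem:plug}(b) again, it now suffices to find hosts $\phi'$, with $\phi'^*\Omega\to\sigma$, all of whose characteristics meet $B$.

The union of the characteristics of $E_\alpha$ through $\phi(B)$ contains a $\T^n$-invariant neighbourhood $B_0$ of $\phi(\Lambda)\cup\bigcup C_i$. The real locus of $E_\alpha\subset\mathbb C^n$ is isotropic and transverse to the characteristics. Its non-negative part is a simplex, which meets each $\T^n$-orbit once. Remove from this simplex small neighbourhoods of the vertices, contained in $B_0$, and call the result $\Delta$. A slightly larger open disc $\Delta'$ projects to an embedded Lagrangian disc in $X$, and it meets $\phi(\Lambda)$ in a segment.

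There is an isotopy of $\Delta'$, compactly supported away from the segment, which takes $\Delta$ into $B_0$. Extend it by \ref{F2} and lift it to $E_\alpha$ by \ref{F3}. We take the support so thin that it misses $\phi(\Lambda)\cup\bigcup C_i$ and contains no entire $\T^n$-orbit. The time-one map $k$ sends some point of each $\T^n$-orbit into $B_0$. Indeed, the orbit either meets $\Delta$, or lies in $B_0$ and contains a fixed point of $k$.

Therefore $k^{-1}\phi(B)$ meets every $\T^n$-orbit. Apply Lemma \ref{lem:host} with $F=\Lambda$ and $\kappa=\phi^{-1}k^{-1}\phi$. Choose $\alpha'\to\alpha$ so that the corresponding circle subgroups become dense in $\T^n$. Since $\phi'\to k^{-1}\phi$, eventually every characteristic of $E_{\alpha'}$ meets $\phi'(B)$.
\end{proof}

\subsection{Moving a point into the core}

Fix a model $\omega$ and a chord path in $Y_j$ with $-4<s<4+\rho$. Let
\[
\gamma(\xi)=(s(\xi),0,\vartheta'(\xi))\in P
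\]
be an injective continuous path with $\vartheta'=0$ for $\xi\le0$. Define the \emph{strip} $\cS\subset P\times\R$ by
\[
\cS=\{(\gamma(\xi),z_j):\xi\le0\}\cup\{(\gamma(\xi),z):\xi\ge0,\ z_-(\xi)-3\le z\le z_+(\xi)+3\}.
\]
Call the first set the \emph{tail}. Call a point of $\cS$ \emph{marginal} if $|z-z_-(\xi)|\le3$ or $|z-z_+(\xi)|\le3$.

On $\R\times\T^m\times\R^m$ use coordinates $(z,\vartheta,I)$, and put $t=I_0-W(y)$ and $p=(y,\vartheta')$. Let $\hat\cS=\{t=0,\ (p,z)\in\cS\}$, a circle bundle over $\cS$. A \emph{tube} is an embedding $\Phi$ of a neighbourhood of $\hat\cS$ into $S$, with $\Phi^*\sigma=dI\wedge d\vartheta$, which satisfies the following condition. There is a smooth map $a(z,I)\in\R^m$, vanishing near the tail, such that
\begin{equation}\label{eq:standard}
\Phi(z,\vartheta,I)=(z,\vartheta-a(z,I),I)
\end{equation}
near each point of $\hat\cS$ which is marginal or is mapped into $K_\Gamma$.

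\begin{lemma}\label{lem:move}
Let $\Phi$ be a tube, and let $q\in\hat\cS$ lie over $(\gamma(1),z^\sharp)$, where $z_-(1)<z^\sharp<z_+(1)$. For small rational $\delta>0$ there are models $\omega_\delta$, whose data tend to those of $\omega$, diffeomorphisms $\psi_\delta$ and points $q_\delta\in S$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\psi_\delta^*\omega_\delta\to\omega$ as $\delta\to0$;
\item $\psi_\delta$ maps $q_\delta$ into the component $Z_j$ of the core of $\omega_\delta$, and is the identity on the other two components;
\item if $\Phi(q)\notin K$, then $q_\delta=\Phi(q)$;
\item if $q$ is marginal and $(z^\sharp,s(1))\in Y_1$, then $q_\delta$ stays in a compact subset of $M_1$.
\end{enumerate}
\end{lemma}

The proof uses the following local statement, which is proved in \S\ref{sec:proof-steer}.

\begin{lemma}\label{lem:steer}
Let $R\subset\cD$ be open subsets of $P\times\R$, with coordinates $(p,\tau)$. Let $T$ be a smooth function on $\cD$ with $\bd_\tau T\ne0$ on $R$. Let $\gamma\subset P$ be an arc from $p_0$ to $p_1$, and let $\mu>0$. Assume that $\gamma\times[-\mu,\mu]\subset\cD$, that $\gamma\times\{\pm\mu\}\subset R$, and that $(p_1,0)\notin R$. Suppose there is $G\in C_c^\infty(\cD)$ such that:
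\begin{enumerate}[label=\textup{(\alph*)}]
\item $\bd_\tau G$ is supported in $R$, and $\bd_\tau(T+G)/\bd_\tau T>0$ on $R$;
\item $T+G$ depends only on $\tau$ near $\gamma\times\{\pm\mu\}$.
\end{enumerate}
Given $e_0>0$, consider $\varpi_\delta=\delta\,de\wedge d\vartheta_0+\omega_P$ on the $\Sc$-bundle over $(-e_0,e_0)\times\cD$. Then there is one function $u\in C_c^\infty((-e_0,e_0)\times R)$ such that, for each $\delta>0$, some compactly supported diffeomorphism $\psi$ satisfies
\[
\psi^*\varpi_\delta=\varpi_\delta+du\wedge(\delta\,d\vartheta_0-dT)
\]
and takes the circle over $(0,p_1,0)$ to the circle over $(0,p_0,0)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:move}]
Write $\varsigma_j=\pm1$ for the sign of $b$ on $Y_j$.

\emph{Step 1: the models.} Let $\bar s=\frac43s_j$, an endpoint of $[-4,4]$. Fix a rational $\epsilon\in(0,\rho/10)$ and put $l(y)=\epsilon(s-\bar s)$. On $\cS$ we have $\epsilon/2\le|l|<9\epsilon$. Choose a neighbourhood $\cD$ of $\cS$ and $e_0>0$ so that
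\begin{equation}\label{eq:range}
\epsilon/3<|e-l|<\rho\qquad\text{on }(-e_0,e_0)\times\cD.
\end{equation}
By compactness, we can also arrange the following for some neighbourhood $\mathcal U$ of $K_\Gamma$. For small $|t|$ the map $\Phi$ is defined over $\cD$, and \eqref{eq:standard} holds at all points mapped into $\mathcal U$.

Take a profile $f_1$ as in the shrinking operation, with $f_1-x$ supported where $|x|<\epsilon/4$, $r>r_0$ and $y$ is very close to $\Gamma$. Define $\omega_\delta$ by
\[
f_\delta=(1-\delta)f+\delta f_1,\qquad W_\delta=W+\delta l.
\]
The tube misses a neighbourhood of $K_\Gamma\cap\{s=s_*\}$, and we recentre there. From now on $x=I_0-W_\delta(y)$. The symbols $t$, $\theta'$, $\vartheta'$, $\Sc$ and $P$ still refer to $W$.

Restrict $\Phi$ to the points over $\cD$ with $t=\delta e$ and $|e|<e_0$. For $\omega_\delta$, the set $K\cap\{I\in J(D)\}$ lies in $\mathcal U\cap\{I_0-W=\delta l\}$. By \eqref{eq:standard} and \eqref{eq:range}, the image of $\Phi$ misses it. This is the purpose of the tilt. So Lemma \ref{lem:plug} gives an embedding $\Phi_\delta=\Theta_\delta^{-1}\circ\Phi$, with $\Phi_\delta^*\omega_\delta=\varpi_\delta$, whose image misses the core. Put $q_\delta=\Phi_\delta(q)$. Then (iii) holds.

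\emph{Step 2: coordinates.} Let $\lambda_\delta(r)=\delta/((1-\delta)v(r)+\delta)$. This is at most $1$, and equals $1$ for $r\ge r_0$. The equation $J_0-W=\delta e$ reads $f_\delta=\delta(e-l)$. By \eqref{eq:range} its solution is $x=(e-l)\lambda_\delta(|b|)$. Hence
\[
\Pi=(e-l)\bigl(T_\delta(z,s)+c_\delta\bigr),\qquad \bd_zT_\delta=\varsigma(b)\lambda_\delta(|b|),
\]
where $T_\delta$ is $1$-periodic in $z$, and the bounded constants $c_\delta$ are chosen so that $T_\delta(z_j,s_j)=0$. Near the tail, $T_\delta=\varsigma_j(z-z_j)$.

Suppose that \eqref{eq:standard} holds at a point, and that $|b|>r_0$ there. Its coordinates are then related to those of its image under $\Phi_\delta$ by
\begin{equation}\label{eq:coords}
\begin{gathered}
e=x+l,\qquad \vartheta_0=\theta_0+\delta^{-1}(T_\delta+c_\delta)+a_0(z,J),\\
\vartheta'=\theta'+x\,\nabla_yT_\delta-(T_\delta+c_\delta)\nabla l+a'(z,J),
\end{gathered}
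\end{equation}
with $z$ and $y$ unchanged. Here $a_0,a'$ are the components of $a$. Taking $e=0$ gives (iv).

We need two properties of $T_\delta$. First, it converges uniformly to a continuous function $T_0$, with $\bd_zT_0=\mathrm{sgn}(b)1_{\{|b|>r_0\}}$ almost everywhere on each circle. Indeed, by \ref{B2} and compactness, the length of $\{z:r\le|b(z,s)|\le r_0\}$ tends to zero as $r\uparrow r_0$, uniformly in $s$.

Second, for each $k$,
\begin{equation}\label{eq:log}
\|T_\delta\|_{C^k}=O(|\log\delta|^{2k}).
\end{equation}
It suffices to prove this for $\lambda_\delta$, just below $r_0$. There \ref{P3} gives $\lambda_\delta=1/(1+\exp\nu)$, where $\nu=\nu_\delta-(r_0-r)^{-1}$ and $\nu_\delta=|\log\delta|+O(1)$. So for $k\ge1$ the $k$th derivative is $O((r_0-r)^{-2k}\exp(-|\nu|))$. Since $(r_0-r)^{-1}\le\nu_\delta+|\nu|$, this gives \eqref{eq:log}.

\emph{Step 3: from the tail to the core.} On the slow region $M_j$ of $\omega$, written in the new coordinate $x$, we have
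\[
\omega_\delta=\delta\,dh\wedge d\theta_0+\omega_P+\varsigma_j\,dx\wedge dz,\qquad h=f_1+l.
\]
In $M_j/\Sc$ consider the curve $\{h=0,\ z=z_j,\ y'=0,\ \theta'=0\}$. Over $\Gamma$ it is the graph $s=\bar s-f_1/\epsilon$ over the $x$-axis. Let $L$ be a slightly prolonged piece of it, joining the point $x=0$ to the point $s=s_j$. The point $x=0$ lies in the core. The field $X_h$ is nowhere tangent to $L$, because its $\theta'$-component is $\nabla l\ne0$.

Take a vector field on $L$, compactly supported in $\{|s-\bar s|<\frac34\}$, whose time-one map sends the point with $|s-\bar s|=\frac12$ to the point $x=0$. It is tangent to the level of $h$. So the Hamiltonian in \ref{F2} can be chosen constant along $X_h$ near $L$: define it on a hypersurface containing $L$ and transverse to $X_h$, extend it by the flow, and cut off. Its time-one map preserves $h$ near $L$. Conjugate this map by the translation of $\theta'$ by $c_\delta\nabla l$, and lift it to a diffeomorphism $\Psi_\delta$ of $S$. Then
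\begin{equation}\label{eq:err1}
\Psi_\delta^*\omega_\delta-\omega_\delta=\delta\,d(h\circ\Psi_\delta-h)\wedge d\theta_0\to0.
\end{equation}
By \eqref{eq:coords}, $\Psi_\delta\circ\Phi_\delta$ maps the circle over $(0,\gamma(-1),z_j)$ into $Z_j$.

We claim that the form \eqref{eq:err1} vanishes on the image of $\Phi_\delta$, after shrinking $\cD$ and $e_0$ independently of $\delta$. On the support of $\Psi_\delta$ we have $J_0-W=O(\delta)$ and $|s-\bar s|<\frac34$, and $y$ is as close to $\Gamma$ as we wish. So a point which $\Phi_\delta$ maps into this support is mapped by $\Phi$ into $\mathcal U$. It satisfies \eqref{eq:standard}, and its value of $s$ forces it to lie near the tail. By \eqref{eq:coords} its image lies near the translate of $L$, where $\Psi_\delta$ preserves $h$. This proves the claim.

\emph{Step 4: the function $G$.} Take a neighbourhood in $\cD$ of the marginal points over which \eqref{eq:standard} holds. Intersect it with $\{|b|>r_0\}$, remove the point $(\gamma(1),z^\sharp)$, and call the result $R_0$. On $R_0$ we have $\bd_zT_\delta=\mathrm{sgn}(b)$ for all $\delta\ge0$. Fix a small $\mu>0$ so that, over each $\gamma(\xi)$, the intervals $[z_--2\mu,z_-]$ and $[z_+,z_++2\mu]$ lie in $R_0$.

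We look for $G\in C_c^\infty(\cD)$ such that $\bd_zG$ is supported in $R_0$, and $\bd_z(T_0+G)$ has the sign of $b$ on $R_0$. We also require that, over each $\gamma(\xi)$, the function $T'=\varsigma_j(T_0+G)$ satisfies
\begin{equation}\label{eq:ineq}
T'(z_--2\mu)<-\mu<T'(z_-),\qquad T'(z_+)<\mu<T'(z_++2\mu).
\end{equation}
These conditions are convex. A function of $z$ which satisfies them over one point of $\gamma$ does so over nearby points. By a partition of unity on $P$, it is enough to solve the problem for a single $\xi$. For $\xi\le0$ take $G=0$.

For $\xi>0$, let $z^\flat\in[z_-,z_-+1)$ be congruent to $z_+$ modulo $1$. Put $G(z_-)=-T_0(z_-)$. On $[z_-,z^\flat]$ put $\bd_zG=-\chi\,\mathrm{sgn}(b)$. Here $0\le\chi<1$ is compactly supported in $R_0\cap(z_-,z^\flat)$, and is close in $L^1$ to the indicator function of that set. Then $T'(z_-)=0$ and $|T'(z^\flat)|<\mu$. Keep $G$ constant on $[z_--2\mu,z_-]$ and on $[z^\flat,z_++2\mu]$. Since $T_0$ is periodic, \eqref{eq:ineq} holds. Finally bring $G$ back to zero within distance $2$ of each end, letting it increase only where $b>r_0$ and decrease only where $b<-r_0$. This is possible by \ref{B1}.

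\emph{Step 5: along the tube.} Choose an open set $R$, with compact closure in $R_0$, containing the support of $\bd_zG$ and the intervals of length $2\mu$ above. Choose $\chi_0\in C_c^\infty(R_0)$ equal to $\mathrm{sgn}(b)$ near $\overline R$. Put $T=T_{\delta_0}$, where $\delta_0$ is so small that \eqref{eq:ineq} still holds with $T$ in place of $T_0$.

On $R_0$ the difference $T_\delta-T$ is locally independent of $z$, and it is uniformly small for $\delta\le\delta_0$. So, for small $\delta_0$, the map
\[
\pi_\delta(p,z)=\bigl(p,\ z+\chi_0(T_\delta-T)\bigr)
\]
is a compactly supported diffeomorphism of $\cD$, and $T\circ\pi_\delta=T_\delta$ on $\pi_\delta^{-1}(R)\subset R_0$. It fixes $(\gamma(-1),z_j)$ and $(\gamma(1),z^\sharp)$. Since it changes only $z$, it preserves $\varpi_\delta$.

By \eqref{eq:ineq}, the equations $\varsigma_j(T+G)=\pm\mu$ define two smooth graphs in $R$ over a neighbourhood of $\gamma$, one through each family of intervals. Choose a new coordinate $\tau(p,z)$, with $\bd_z\tau>0$, which equals $\varsigma_j(T+G)$ near these graphs and vanishes at $(\gamma(-1),z_j)$ and $(\gamma(1),z^\sharp)$. Lemma \ref{lem:steer} now gives $u$ and $\psi$.

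Let $\psi_\delta'$ be the diffeomorphism $\Phi_\delta\pi_\delta^{-1}\psi\pi_\delta\Phi_\delta^{-1}$, extended to $S$ by the identity. By \eqref{eq:coords},
\begin{equation}\label{eq:err2}
\begin{aligned}
\psi_\delta'^*\omega_\delta-\omega_\delta&=d(u\circ\pi_\delta)\wedge(\delta\,d\vartheta_0-dT_\delta)\\
&=\delta\,d(u\circ\pi_\delta)\wedge d(\theta_0+a_0).
\end{aligned}
\end{equation}
The function $u$ is independent of $\delta$ and of $\vartheta_0$. By \eqref{eq:coords} and \eqref{eq:log}, each $C^k$ norm of $u\circ\pi_\delta$, as a function on $S$, is bounded by a power of $|\log\delta|$. So \eqref{eq:err2} tends to zero.

Put $\psi_\delta=\Psi_\delta\circ\psi_\delta'$. It satisfies (ii). By the claim in Step 3, $\psi_\delta^*\omega_\delta-\omega_\delta$ is the sum of \eqref{eq:err1} and \eqref{eq:err2}. Since $\omega_\delta\to\omega$, this proves (i).
\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}

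\subsubsection{Embedded strips}\label{sec:strips}

Let $\cV=\{I\in V\}$ be a neighbourhood of $\Lambda$ on which \ref{H2} holds. Since $m\ge2$ and $\alpha$ is rational, there is a non-zero $k\in\Z^m$ which annihilates $\Sc$ and has $\ip{k,\alpha}\in\Z$. We will apply Lemma \ref{lem:host} with $\alpha'\to\alpha$ such that
\[
\eta=\ip{k,\alpha-\alpha'}\ne0.
\]
Take a chord path in $Y_j$ lying over $V$, with $|z_\pm|\le1/(4|\eta|)+O(1)$. Define $\gamma$ by $\vartheta'(\xi)=\eta\max(\xi,0)\vartheta^*$, where $\vartheta^*$ is a fixed vector with $\ip{k,\vartheta^*}=\frac12$. Then $\gamma$ is injective. Let $\Phi_0$ be the map \eqref{eq:standard} with
\[
a(z,I)=\nabla_IA'(z,I)-\nabla_IA'(z_j,I)+(z-z_j)\alpha'.
\]
By \eqref{eq:gauge}, $\Phi_0$ is a local diffeomorphism which pulls $\phi_{\alpha',A'}^*\Omega$ back to $dI\wedge d\vartheta$. By \ref{H1} and \eqref{eq:gauge}, $a$ vanishes near the tail.

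For small $\eta$, the map $\Phi_0$ is injective on $\hat\cS$, and so is an embedding near it. Indeed, suppose two points, over $\xi$ and $\tilde\xi$, have the same image. Their $z$-coordinates differ by an integer $i$, and their $\vartheta$-coordinates differ by $i\alpha'$. Pairing with $k$ gives
\[
\eta\bigl(i+\tfrac12\max(\xi,0)-\tfrac12\max(\tilde\xi,0)\bigr)\in\Z.
\]
This number has absolute value at most $\frac12+o(1)$, so it is zero. Hence $i=0$, and the points coincide.

\subsubsection{Open sets which meet $Z_1$}\label{sec:Z1}

Suppose $U$ meets $Z_1$. We show that $(\omega,U)$ is good by induction on the number of components of $Z$ which $U$ misses. If there are none, use Lemma \ref{lem:core}.

Suppose $U$ misses $Z_j$. Apply Lemma \ref{lem:host} with $F=\Lambda$ and $\kappa=\mathrm{id}$, and take the chord path of \ref{B5}. Since $\Phi_0(\hat\cS)\subset\Lambda$, the map $\Phi_0$ is a tube for the new host. By \ref{R1} we may replace $\omega$ by the new model.

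Apply Lemma \ref{lem:move} with $q$ as in (iv). Along a sequence $\delta\to0$, the points $q_\delta$ converge in $M_1$. By \ref{F1}, after applying a symmetry supported in $M_1$, the set $U$ contains the limit and still meets $Z_1$. For small $\delta$ in the sequence, $\psi_\delta(U)$ meets the component $Z_j$ of the core of $\omega_\delta$, and also each component met by $U$. By induction $(\omega_\delta,\psi_\delta(U))$ is good. By \ref{R1}, so is $(\omega,U)$.

\subsubsection{Arbitrary open sets}

After shrinking, $U$ contains a point which lies outside $K$ or has $f\ne0$. By Lemma \ref{lem:plug}(a), its characteristic leaves $K$. By \ref{R2} we may therefore assume $U\cap K=\emptyset$.

Fix $s^\sharp\in(4,4+\rho)$ so close to $4$ that $\cV$ contains the set
\[
\Lambda^\sharp=\{x=0,\ y'=0,\ 4\le s\le s^\sharp\}.
\]
By \eqref{eq:gauge}, the function
\[
\Xi=\ip{k,\ \theta+\nabla_IA(z,I)-\nabla_IA(0,I)+z\alpha}\in\T
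\]
is constant on the characteristics of $\sigma$ in $\cV$. So
\[
F=\Lambda\cup\bigl(\Lambda^\sharp\cap\{\Xi=\pm\tfrac14\}\bigr)
\]
is a compact union of characteristics. Let $q_0\in\Lambda^\sharp$ be the point with $z=0$, $\theta=0$ and $s=s^\sharp$. Its characteristic has $\Xi=0$ and $s=s^\sharp$, so it misses $F$ and $K_*$.

Recall that $X$ has dimension $2m\ge4$, and that the image of $\Lambda$ does not separate it. The image of $F\setminus\Lambda$ has dimension $m$. The image of $K_*$ has dimension at most $2$, since $\bd_z$ is characteristic near $K$. So the complement in $X$ of the image of $F\cup K_*$ is open, dense and connected. Use \ref{F1} and \ref{F3}, followed by a motion along characteristics. We obtain a diffeomorphism $\kappa$ preserving $\sigma$, with $\kappa^{-1}(q_0)\in U$, which is the identity near $F$, near $K_*$ and near the circles $\phi^{-1}(C_i)$.

When $n=3$ the support of $\kappa$ may still cross $K_\Gamma\setminus\Lambda$. We remove these crossings by sliding. Take $s_*'$ so close to $-4$ that $\kappa$ is the identity near the new set $K_\Gamma$. Perform the sliding away from $\Lambda\cup\Lambda^\sharp$ and from the support of $\kappa$. All the properties of $\kappa$ listed above persist, and \ref{H2} still holds on a smaller neighbourhood $\cV$ of $\Lambda\cup\Lambda^\sharp$. So we may assume that $\kappa$ is the identity near $K_\Gamma$.

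Now apply Lemma \ref{lem:host} to $F$ and $\kappa$. Take the chord path of \ref{B4} with $N=\lfloor1/(4|\eta|)\rfloor$, and prolong it by increasing $s$ from $3$ to $s^\sharp$ with $z_\pm$ fixed. With $\Phi_0$ as in \S\ref{sec:strips}, put
\[
\Phi=\kappa'\circ\Phi_0,\qquad \kappa'=\phi'^{-1}\circ\phi_{\alpha',A'}.
\]
Then $\Phi$ is an embedding which pulls $\phi'^*\Omega$ back to $dI\wedge d\vartheta$. Moreover $\kappa'\to\kappa^{-1}$ on $\cV$, and $\kappa'$ is the identity on a fixed neighbourhood $F'$ of $F$.

We check that $\Phi$ is a tube when $\alpha'$ is close to $\alpha$. We have $\Phi_0(\hat\cS)\subset\Lambda\cup\Lambda^\sharp$, and $\Xi\circ\Phi_0=\eta z+o(1)$ on $\hat\cS$. A marginal point with $s\ge4$ has $z=\pm N+O(1)$. Hence $\Phi_0$ maps all marginal points into $F'$, where $\Phi=\Phi_0$. The points not mapped into $F'$ are mapped into the fixed compact set $\Lambda^\sharp\setminus F'$. This set misses $K_\Gamma$, and so does its image under $\kappa^{-1}$. Thus $\Phi$ maps none of these points into $K_\Gamma$, as required.

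Let $q\in\hat\cS$ be the point over $(\gamma(1),0)$ with $\vartheta=\eta\vartheta^*$. Then $\Phi(q)\to\kappa^{-1}(q_0)$, so eventually $\Phi(q)\in U$ and $\Phi(q)\notin K$. Fix such an $\alpha'$, and apply Lemma \ref{lem:move} to the model with host $\phi'$. By (ii) and (iii), $\psi_\delta(U)$ meets the component $Z_1$ of the core of $\omega_\delta$. By \S\ref{sec:Z1}, the pair $(\omega_\delta,\psi_\delta(U))$ is good. Let $\delta\to0$, and then $\alpha'\to\alpha$. Two applications of \ref{R1} show that $(\omega,U)$ is good.\hfill$\square$

\appendix
\section{Two Moser arguments}

\subsection{Proof of Lemma \ref{lem:host}}\label{sec:proof-host}

Choose a smooth function $\varrho(z,s)$, supported in $\cN$, with $\int_0^1\varrho\,dz=1$. Put
\[
A'=A-\ip{\alpha'-\alpha,I}\int_0^z(1-\varrho)\,dz.
\]
Near $F$ the map $\phi_{\alpha',A'}$ tends to $\phi\circ\kappa$. So there are diffeomorphisms $\tilde\phi:S\to E_{\alpha'}$ which tend to $\phi\circ\kappa$ and equal $\phi_{\alpha',A'}$ on a fixed neighbourhood of $F$. By \eqref{eq:gauge} we can write $\tilde\phi^*\Omega=\sigma+d\lambda$, where $\lambda\to0$ and $\lambda=\ip{\alpha'-\alpha,I}\varrho\,dz$ on a fixed neighbourhood of $F$.

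Fix a compact neighbourhood $K_1$ of $K$, disjoint from the support of $\varrho$, near which $\sigma=\sigma_0$. Then $\lambda=0$ on a fixed neighbourhood of $F\cap K_1$. For $0\le\tau\le1$ let $\sigma_\tau=\sigma+\tau\,d\lambda$. Near $K_1$, let $V_\tau$ be the generator of $\ker\sigma_\tau$ with $dz(V_\tau)=1$. It tends to $\bd_z$.

We solve $V_\tau h_\tau=-\lambda(V_\tau)$ on $K_1$. Each point of $K_1\setminus F$ lies on a characteristic segment of $\sigma$ which ends just outside $K_1$. This segment misses $F$, since $F$ is a union of characteristics. Using a fixed partition of unity, split $-\lambda(V_\tau)$ into finitely many terms supported near such points. Integrate each term forward along $V_\tau$ in a thin flow box, and cut off outside $K_1$. The sum $h_\tau$ tends to zero and vanishes on a fixed neighbourhood of $F$.

On $K_1$ there is now a unique vector field $Y_\tau$ with $dz(Y_\tau)=0$ and $\iota_{Y_\tau}\sigma_\tau=-\lambda-dh_\tau$. Cut it off near $\bd K_1$, and let $\nu$ be its time-one map. Then $\nu$ tends to the identity and equals the identity near $F$. Also $\nu^*\sigma_1=\sigma_0$ near $K$. Both neighbourhoods are independent of $\alpha'$.

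Thus $\tilde\phi\circ\nu$ satisfies \ref{H1} and \ref{H2}, and it satisfies \ref{H3} up to an error tending to zero. Recentring gives $\phi'$. It takes place away from $F$, because the value of $I$ on the torus in \ref{H3} is not in $V$.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:steer}}\label{sec:proof-steer}

Choose $\varrho(\tau)$ equal to $1$ on $[-\mu,\mu]$ and supported in a slightly larger interval. Choose a neighbourhood $P_0$ of $\gamma$ so that $\overline P_0\times\mathrm{supp}\,\varrho$ is a compact subset of $\cD$, and $\overline P_0\times\mathrm{supp}\,\varrho'$ lies in the part of $R$ where (b) holds. Then choose, in this order:
\begin{itemize}
\item $\varphi\in C_c^\infty((-e_0,e_0))$, with $\varphi(e)=e$ near $0$, $|\varphi|\le\epsilon$ and $-\epsilon\le\varphi'\le1$, for a small $\epsilon>0$;
\item a cut-off function $\chi(e)$, with $\chi(0)=1$, supported where $\varphi'=1$;
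\item a function $H_0$ on $P$, supported very near $\gamma$, whose time-one map takes $p_1$ to $p_0$, and with $|\chi'H_0|\le\epsilon$. It exists by \ref{F2}, applied to a smooth arc near $\gamma$.
\end{itemize}

The slices $\{\tau=\mathrm{const}\}$ are symplectic for $\varpi_\delta$. On each slice, let $\psi_1$ be the time-one map of $\varrho(\tau)\chi(e)H_0(p)$, and $\psi_2$ the time-one map of $\varphi(e)G(p,\tau)$. Both preserve $e$. Their composite $\psi_1\psi_2$ takes the circle over $(0,p_1,0)$ to the circle over $(0,p_0,0)$.

Let $g^r$ be the flow of $G(\cdot,\tau)$ on $P$, and put $H_1=H_0\circ g^{\varphi(e)}$. The usual formula for a path of Hamiltonian diffeomorphisms gives
\[
(\psi_1\psi_2)^*\varpi_\delta=\varpi_\delta+dH\wedge d\tau,
\]
where
\[
H=\varrho'\chi H_1+H_2,\qquad H_2=\int_0^{\varphi(e)}\bd_\tau G\circ g^r\,dr.
\]
The function $H$ is independent of $\delta$. For small $\epsilon$ it is supported over a fixed compact subset of $R$.

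Introduce the closed one-form $\beta=\delta\,d\vartheta_0-dT$. Then
\[
(\psi_1\psi_2)^*\varpi_\delta=de\wedge\beta+\Omega_1,\qquad\text{where }\ \Omega_r=\omega_P+de\wedge dT+r\,dH\wedge d\tau.
\]
Below, Hamiltonian vector fields are taken on $P$. On a level of $e$, the kernel of $\Omega_r$ is spanned by $\bd_\tau-rX_H$. The contraction of this vector with $\Omega_r$ is $-\Delta_r\,de$, where
\[
\Delta_r=\bd_\tau T+r(\bd_eH-X_HT).
\]
So $\Omega_r$ is non-degenerate wherever $\Delta_r\ne0$. Since $\bd_eH_1=-\varphi'X_{H_1}G$, we have
\[
\Delta_1=\bd_\tau T+\varphi'\,\bd_\tau G\circ g^{\varphi}-X_{H_2}T+\varrho'\chi'H_1-\varrho'\chi\,X_{H_1}(T+\varphi'G).
\]
The last term vanishes, by (b) and the choice of $\chi$. Therefore
\[
\Delta_1=\bd_\tau T+\varphi'\bd_\tau G+O(\epsilon).
\]
By (a), for small $\epsilon$ this has the sign of $\Delta_0=\bd_\tau T$ on the support of $H$. Since $\Delta_r$ is affine in $r$, every $\Omega_r$ with $0\le r\le1$ is symplectic on $(-e_0,e_0)\times R$.

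Moser's argument, with primitive $H\,d\tau$, gives a compactly supported isotopy of $(-e_0,e_0)\times R$ whose final map $\nu$ satisfies $\nu^*\Omega_1=\Omega_0$. It is independent of $\delta$, and it fixes $(0,p_1,0)$. Lift the isotopy along $\ker\beta$. The lift preserves $\beta$, since $\beta$ is closed. Put $\psi=\psi_1\psi_2\nu$ and $u=e\circ\nu-e$. Then
\[
\psi^*\varpi_\delta=d(e\circ\nu)\wedge\beta+\Omega_0=\varpi_\delta+du\wedge\beta,
\]
as required.\hfill$\square$

\end{document}
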